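# Measure treeable does not imply treeable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a free Borel action of a countable group whose orbit equivalence relation is treeable almost everywhere for every Borel probability measure, but is not treeable. We also construct a relation that is treeable almost everywhere for every measure, but is not Borel reducible to any free action of a countable group. No measure can witness either of these non-reducibility results. Finally, we deduce from a recent theorem of Steifer that a measure universal relation need not be universal.

## 1. Introduction

We write CBER for countable Borel equivalence relation. A CBER is *treeable* if its classes are the components of a Borel forest. It is *essentially free* if it is Borel reducible to the orbit relation of a free Borel action of a countable group. There is a universal treeable relation $E_{\infty T}$, and it is generated by a free action of $\mathbb F_2$. A CBER $E$ is treeable if and only if $E\le_B E_{\infty T}$ [JKL, §3].

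Following [CM], write $E\le_M E'$ if, for every Borel probability measure on the domain of $E$, the restriction of $E$ to some conull Borel set is Borel reducible to $E'$. The relation $E$ is *measure treeable* if $E\le_M E_{\infty T}$. It is *measure universal* if $E'\le_M E$ for every CBER $E'$.

### Previous results

Marks, Rossegger and Slaman [MRS] observe that all known nontrivial non-reducibility results for CBERs use Borel probability measures, and they ask for tools that go further. Baire category alone cannot serve, since every CBER is generically hyperfinite [KM, Theorem 12.1]. They prove a similar negative result for Hausdorff measures. The sharp form of their problem is to prove $E\not\le_B E'$ in a case where $E\le_M E'$.

* The known proofs of non-treeability, such as [A1, G, H2], show that treeability fails on every conull set for some measure. Conley, Gaboriau, Marks and Tucker-Drob [CGMT] proved measure treeability for many relations, including all free actions of surface groups. To my knowledge it was open whether measure treeability implies treeability. This is the treeable counterpart of the question whether measure hyperfinite relations are hyperfinite; see [K] for background.
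* Thomas [T1] found the first CBERs that are not essentially free, using Popa's superrigidity theorem. Hjorth [H1] found one for which the failure is witnessed by an ergodic measure.
* Marks [M] separated Borel from measurable solvability for combinatorial problems on a given graph. Treeability is different, since any graph with the given components is allowed.
* Steifer [S] recently proved that Turing equivalence is not universal. His theorem concerns maps defined on all Turing degrees and does not address treeability.

### New results

**Theorem A.** *There is a free Borel action of a countable group whose orbit equivalence relation is measure treeable but not treeable.*

**Theorem B.** *There is a measure treeable CBER that is not essentially free. It admits no countable-to-one Borel homomorphism to the orbit relation of a free Borel action of a countable group.*

Theorem B also reproves Thomas's theorem without superrigidity. Taking disjoint unions of $E_{\infty T}$ with the first example, and then with both examples, gives the following.

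**Corollary.** *There are CBERs $E_{\infty T}<_B E'<_B E''$ with $E''\le_M E_{\infty T}$.*

One of the four problems listed in [MRS] is whether measure universal relations are universal [MSS, Question 3.13]. The answer is negative.

**Theorem C.** *There is a measure universal CBER that is not universal.*

Theorem C is a short deduction from Steifer's theorem, which does the main work. Theorems A and B do not use [S].

The other three problems listed in [MRS] concern Borel boundedness, amenability and increasing unions, and they are not settled here. Section 8 shows that our method cannot separate measure hyperfiniteness from hyperfiniteness.

### The idea

Over each vertex of the Kechris–Solecki–Todorčević forest $G_0$ we place a measure-preserving action of a free group. Over each edge of $G_0$ we make the two fibres run parallel along a large subgraph.

In a treeing, one of the two fibres must then reroute many of its edges through the other side, and a fibre can do this for only finitely many neighbours. So a treeing orients $G_0$ with finite out-degrees. Such an orientation exists almost everywhere for every measure, but Baire category rules out a Borel one. The obstruction thus combines category in the base with measure in the fibres.

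### Standard facts

We use the Lusin–Novikov theorem without comment. If a countable-to-one Borel map is constant on the classes of a CBER, then that relation is smooth and has a Borel transversal.

We use *Britton's lemma* [LS, Chapter IV] in the following form. Let $G$ be obtained from a group $B$ by adjoining letters $x_i$, where $x_i$ commutes with a subgroup $B_i\le B$. Then $B$ embeds in $G$. Moreover, a word that contains some $x_i^{\pm1}$ and represents $1$ has a subword $x_j^{-\epsilon}bx_j^{\epsilon}$, where $\epsilon=\pm1$ and $b$ is a word in $B$ representing an element of $B_j$.

## 2. The construction

Let $V$ be the free group on a set $S$ of $k=64$ letters. Words act from right to left.

### 2.1. Two sequences of subgraphs

Suppose $V$ acts on a standard probability space $(Z,\nu_Z)$, preserving the measure. We view $(z,a)\in Z\times S$ as an edge from $z$ to $az$, and edges may be crossed in either direction. The *size* of a Borel set $C\subseteq Z\times S$ is
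$$|C|=\sum_{a\in S}\nu_Z\{z:(z,a)\in C\}.$$
Call $C$ *rayless* if no infinite reduced word labels a path in $C$. We need Borel sets $C_n\subseteq Z\times S$, for $n\in\mathbb N$, such that:

* **(C1)** $|C_n|\ge2$ for every $n$.
* **(C2)** $\bigcap_{n\in I}C_n$ is rayless for every infinite $I\subseteq\mathbb N$.

We give two examples. In both, $Z$ is an invariant conull Borel subset of a product $\prod_n Z_n$, and membership of $(z,a)$ in $C_n$ depends only on $(z_n,a)$.

**The Bernoulli example.** Let $Z_n=\{\pm1\}^{V\times S}$ with the fair coin measure and the action $(gz_n)(h,a)=z_n(hg,a)$. Put
$$C_n=\{(z,a):z_n(1,a)=1\}.$$
Then $|C_n|=32$. For any eight distinct indices, the probability that a reduced path of length $\ell$ from $z$ lies in all eight sets is at most $128^\ell\,2^{-8\ell}$. This tends to $0$. So (C2) holds after removing an invariant null set.

**The periodic example.** Let $Q_n$ be a finite quotient of $V$ into which the ball of radius $n$ injects. Let $Z_n$ be the finite set of functions from $Q_n$ to the two-element subsets of $S$. Give it the uniform measure and the action $(gz_n)(q)=z_n(qg)$. Put
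$$C_n=\{(z,a):a\in z_n(1)\}.$$
Then $|C_n|=2$. Let $\Sigma_n$ be the corresponding finite labelled multigraph on $Z_n$.

The directed adjacency matrix of $\Sigma_n$ has row sums $2$ and column sums at most $k$, so its norm is at most $\sqrt{2k}$. Hence at most $\sqrt{|Z_n|}\,(2\sqrt{2k})^m$ words of length $m$ label a $C_n$-path from a given point.

A fixed reduced word of length $m$ labels a $C_m$-path from a random point with probability at most $(2/k)^m$. Indeed, the path visits distinct elements of $Q_m$, and at each of them it prescribes at most two outgoing labels. One prescribed label occurs with probability $2/k$, and two occur with probability $1/\binom k2\le(2/k)^2$.

For $m\ne n$, independence shows that $C_n\cap C_m$ contains a reduced path of length $m$ from $z$ with probability at most $\sqrt{|Z_n|}\,2^{-m/2}$. By Borel–Cantelli, almost surely this happens for only finitely many $m$ for each $n$. So (C2) again holds after removing an invariant null set.

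Until the end of Section 4, the sequence $(C_n)$ may be either example.

### 2.2. The fibre

Let $\Theta$ be the free group on letters $t_0,t_1,\dots$, and let $F=V*\Theta$. Let $F$ act on $Z$, with $\Theta$ acting trivially. We extend this action so that $t_n$ commutes with the edges of $C_n$ and no further relations hold.

For $z\in Z$, let $N_z\le F$ be generated by the elements
$$v^{-1}(t_n^{-1}a^{-1}t_na)v\qquad(v\in F,\ (vz,a)\in C_n).$$
Let $N_z^j$ be generated by $N_z$ and all conjugates of the letters $t_n$ with $n\ge j$. These subgroups depend on $z$ in a Borel way, and they have the following properties.

1. $N^j_{gz}=gN^j_zg^{-1}$ for $g\in F$.
2. $N_z^j$ lies in the kernel of the retraction $F\to V$. So it acts trivially on $Z$ and meets $V$ trivially.
3. $N_z^j$ depends only on $z_0,\dots,z_{j-1}$.
4. $\bigcap_jN_z^j=N_z$.

The first three are immediate. For the fourth, the retraction of $F$ that kills the $t_n$ with $n\ge j$ maps $N_z^j$ into $N_z$, and it fixes any given word once $j$ is large.

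We realize these subgroups as stabilizers by labelling cosets at random, as in [AGV]. Let $Y$ be the standard Borel space of tuples $y=(z,\lambda_0,\lambda_1,\dots)$, where $z\in Z$ and each $\lambda_j:F\to[0,1]$ satisfies
$$\lambda_j(w)=\lambda_j(w')\iff wN_z^j=w'N_z^j .$$
By (1), $F$ acts on $Y$ coordinatewise, with $(g\lambda_j)(w)=\lambda_j(wg)$. By (2) and (4), the stabilizer of $y$ is exactly $N_z$.

Choose $z$ according to $\nu_Z$, and give all cosets of all the $N_z^j$ independent uniform labels. This defines an $F$-invariant probability measure $\nu$ on $Y$. We lift $C_n$ to $Y\times S$ and measure sizes there using $\nu$.

The group $V$ acts freely on $Y$, and
$$t_n^{\pm1}ay=at_n^{\pm1}y\qquad\text{whenever }(y,a)\in C_n. \tag{$*$}$$

For an edge $e\in Z\times S$, put $\Theta_e=\langle t_n:e\in C_n\rangle$.

**Lemma 2.1.** *Suppose a word $w$ fixes $y=(z,\dots)$ and contains a letter from $S^{\pm1}$. Then $w=w_2\,s^{-1}u\,s\,w_1$ as a word, where $s\in S^{\pm1}$ and $u$ is a word in the letters $t_n^{\pm1}$ representing an element of $\Theta_e$. Here $e$ is the edge that $s$ crosses from $w_1z$.*

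*Proof.* Form a group $G$ by adjoining to $\Theta$ a letter $x_e$ commuting with $\Theta_e$, for each edge $e$ in the orbit of $z$. Read a word starting at $z$. Keep each letter $t_n^{\pm1}$, and replace each letter $a^{\pm1}$ by $x_e^{\pm1}$, where $e$ is the edge it crosses.

On the stabilizer of $z$ this defines a homomorphism to $G$. It kills the generators of $N_z$, so it kills $w$. Now apply Britton's lemma. ∎

### 2.3. The equivalence relation

Let $X=2^{\mathbb N}$. Fix strings $\sigma_n\in2^n$ such that every finite binary string is extended by some $\sigma_n$. The graph $G_0$ of [KST] has an edge of *level* $n$ from $\sigma_n0r$ to $\sigma_n1r$ for each $r\in2^{\mathbb N}$. Each vertex meets at most one edge of each level.

Let $[x]_n$ be the set of points that agree with $x$ in all coordinates $i\ge n$. By induction on $n$, the edges of level less than $n$ form a tree on each $[x]_n$. So $G_0$ is a forest whose components are the classes of eventual equality, $E_0$. The endpoints $x,x'$ of a level $n$ edge satisfy $[x]_n\cap[x']_n=\varnothing$.

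**Definition.** Let $E$ be the CBER on $X\times Y$ generated by:

* the *horizontal* edges from $(x,y)$ to $(x,ay)$, for $a\in S$;
* the *vertical* edges from $(x,y)$ to $(x',t_ny)$, whenever $G_0$ has a level $n$ edge from $x$ to $x'$.

Each component of the vertical edges covers a component of $G_0$. Since $G_0$ is a forest, this covering is an isomorphism.

## 3. The relation $E$ is measure treeable

Write $(x,y,a)$ for the horizontal edge from $(x,y)$ to $(x,ay)$. If $G_0$ has a level $n$ edge from $x$ to $x'$ and $(y,a)\in C_n$, call $(x,y,a)$ and $(x',t_ny,a)$ *opposite*. By $(*)$, they are opposite sides of a square whose other two sides are vertical.

A *ladder* is a class of the equivalence relation generated by being opposite. Its members are its *rungs*. The ladder through $(x,y,a)$ has exactly one rung over each vertex of its *shadow*, which is the subtree of $G_0$ reachable from $x$ using only levels $n$ with $(y,a)\in C_n$.

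The initial vertices of the rungs of a ladder lie in one vertical component, and so do the terminal vertices. Ladders are the hyperplanes of a square complex; compare their use in [CPTT].

**Lemma 3.1.** *In each $E$-class, the multigraph whose vertices are the vertical components and whose edges are the ladders is a tree.*

*Proof.* It is clearly connected. Suppose it has a cycle of distinct ladders. Choose a rung in each, and join consecutive rungs by vertical geodesics. This gives a closed path in $X\times Y$, and Lemma 2.1 applies to its word.

The resulting subword $u$ labels a vertical geodesic, so it is reduced. Hence $e\in C_n$ for every letter $t_n^{\pm1}$ of $u$. The two rungs at the ends of this geodesic therefore lie in the same ladder, a contradiction. ∎

**Proposition 3.2.** *For every Borel probability measure $\mu$ on $X$, there is an $E_0$-invariant conull Borel set $X'$ such that $E$ is treeable on $X'\times Y$. In particular, $E$ is measure treeable.*

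*Proof.* Replacing $\mu$ by a weighted sum of its translates under finite bit flips, we may assume that the $E_0$-saturation of a null set is null. Steps 1 and 2 are a version of Adams's end selection argument [A2].

*Step 1: a fractional orientation.* Orient each finite tree $[x]_n$ towards its lexicographically least vertex. For adjacent $x,x'$, let $\varphi_n(x,x')=1$ if their edge has level less than $n$ and points from $x$ to $x'$. Otherwise let $\varphi_n(x,x')=0$. Then $\sum_{x'}\varphi_n(x,x')\le1$, and $\varphi_n(x,x')+\varphi_n(x',x)=1$ on edges of level less than $n$.

Identify an ordered edge with its first vertex and its level $i$. Give the set of ordered edges the finite measure obtained from $\mu$ and the weights $2^{-i}$. By weak compactness in $L^2$ and Mazur's lemma, there are convex combinations of $\{\varphi_n:n\ge j\}$ that converge almost everywhere as $j\to\infty$.

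Discard the saturation of the exceptional set. On the remaining invariant conull Borel set $X'$, the limit is a Borel function $\varphi\ge0$ with
$$\varphi(x,x')+\varphi(x',x)=1,\qquad \sum_{x'}\varphi(x,x')\le1.$$

*Step 2: three cases.* Direct an edge from $x$ to $x'$ if $\varphi(x,x')>1/2$. Call it *neutral* if $\varphi(x,x')=1/2$. A vertex has at most one outgoing edge and at most two neutral edges, and it cannot have both kinds. Call it a *sink* if it has no outgoing edge.

The path between two sinks consists of neutral edges. Otherwise, after possibly reversing the path, consider its first forward-pointing edge. The tail of this edge is not a sink, so there is a preceding edge. That edge is neither neutral nor outgoing at this tail, so it also points forward, a contradiction.

Thus the sinks in a component of $G_0$ span a connected graph of degree at most $2$, or there are none. This divides $X'$ into three invariant Borel sets.

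* **(i)** The sinks form a finite path or a ray. Call its lexicographically least endpoint the *root*.
* **(ii)** The sinks form a bi-infinite line $L$.
* **(iii)** There are no sinks. Each vertex $x$ has a unique out-neighbour $p(x)$.

*Step 3: short ladders.* In case (ii), call a ladder *long* if its shadow contains $L$. In case (iii), call it long if its shadow is closed under $p$. All other ladders are *short*.

We select one rung of each short ladder in a Borel way, by selecting a vertex of its shadow $W$.

* In case (i), take the vertex of $W$ nearest the root.
* In case (ii), if $W\cap L=\varnothing$, take the vertex of $W$ nearest $L$. Otherwise take the lexicographically least endpoint of the proper interval $W\cap L$.
* In case (iii), take the vertex $x\in W$ with $p(x)\notin W$. It is unique, because a path between two such vertices would contain a vertex with two outgoing edges.

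*Step 4: long ladders.* We construct a Borel forest $T'$ whose components are those of the graph of vertical edges and long rungs. In case (i), take all vertical edges.

Now let $x\in L$ in case (ii), or let $x$ be arbitrary in case (iii). The components of the graph of long rungs on $\{x\}\times Y$, including singletons, are called *blocks*.

Every long rung over $x$ lies in $C_n$ for each level $n$ that occurs on $L$, or respectively on the forward ray from $x$. Infinitely many levels occur there, since the sets $[x]_n$ are finite. By (C2), König's lemma and freeness of the $V$-action on $Y$, every block is a finite tree. We can therefore make Borel choices inside blocks.

In case (iii), the vertical edges over $x\to p(x)$ carry each block into a block. Let $T'$ consist of all long rungs and one such vertical edge from each block. Contracting the blocks gives the graph of a function lying over $p$. This function has no periodic points, so $T'$ is a forest. It connects the endpoints of every vertical edge.

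In case (ii), the vertical edges over an edge of $L$ match blocks bijectively with blocks. Let $T'$ consist of:

* the long rungs over $L$;
* one vertical edge for each matched pair of blocks;
* all vertical edges over edges of $G_0$ not in $L$.

After contracting the blocks, the part over $L$ covers $L$, so it is a union of lines. The remaining edges attach disjoint trees to its vertices. Hence $T'$ is a forest. It connects the endpoints of every vertical edge. It also connects the endpoints of every long rung, since each long ladder has a rung over $L$.

*Step 5: the treeing.* Contract the long ladders in the tree of Lemma 3.1. The result is a tree whose vertices are the components of $T'$ and whose edges are the short ladders. Adding the selected rung of each short ladder to $T'$ therefore gives a Borel treeing of $E$ on $X'\times Y$.

Given a measure on $X\times Y$, apply this to its projection to $X$. ∎

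## 4. The relation $E$ is not treeable

We need one fact about category and one about measure. The first is the standard argument for $G_0$ from [KST].

**Lemma 4.1.** *For every Borel function $m:X\to\mathbb N$, some edge of $G_0$, say of level $n$ from $x$ to $x'$, satisfies $m(x),m(x')\le n$.*

*Proof.* Some set $m^{-1}(j)$ is comeager in the cylinder of a string of length at least $j$. Choose $\sigma_n$ extending this string, so that $n\ge j$. For comeager many $r$, both $\sigma_n0r$ and $\sigma_n1r$ lie in $m^{-1}(j)$. ∎

**Lemma 4.2.** *Let $C\subseteq Y\times S$ be Borel, and let $g_a,g_a'\in F$ for $a\in S$. Join $g_ay$ to $g'_ay$ for each $(y,a)\in C$. Suppose that the resulting multigraph is a forest, and that a countable-to-one Borel map is constant on its components. Then $|C|\le1$.*

*Proof.* Choose a root in each component in a Borel way. Send each edge to its endpoint farther from the root. This map $C\to Y$ is injective, and it is piecewise given by measure-preserving transformations. ∎

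The next proof uses the bridge between two disjoint subtrees, as in the classical arguments against treeability of products [A1, H2].

**Proposition 4.3.** *$E$ is not treeable.*

*Proof.* Suppose $T$ is a Borel treeing of $E$. Let $D_n(x)$ be the set of $(y,a)$ such that the $T$-geodesic from $(x,y)$ to $(x,ay)$ leaves $[x]_n\times Y$. Geodesics are finite, so these sets decrease to $\varnothing$ as $n\to\infty$. Hence
$$m(x)=\min\{n:|D_n(x)|<1/2\}$$
is a well-defined Borel function. Take $n,x,x'$ from Lemma 4.1, and put
$$C=\{(y,a)\in C_n:(y,a)\notin D_n(x)\text{ and }(t_ny,a)\notin D_n(x')\}.$$
By (C1) and the invariance of $\nu$, we have $|C|>1$.

Let $Q\subseteq Y$ be a component of the forest $C$. The $T$-convex hull $H$ of $\{x\}\times Q$ lies in $[x]_n\times Y$. By $(*)$, the $T$-convex hull $H'$ of $\{x'\}\times t_nQ$ lies in $[x']_n\times Y$. So $H$ and $H'$ are disjoint subtrees of the same component of $T$.

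Every geodesic from a point of $H$ to a point of $H'$ runs inside $H$, then along the unique bridge from $H$ to $H'$, and then inside $H'$.

Let $\beta(y)$ be the first point outside $[x]_n\times Y$ on the $T$-geodesic from $(x,y)$ to $(x',t_ny)$. For $y\in Q$, this is the first such point on the bridge. Thus $\beta$ is constant on the components of $C$. It is Borel, and it is countable-to-one because $\beta(y)\mathrel E(x,y)$. This contradicts Lemma 4.2. ∎

## 5. Proof of Theorem A

In this section $E$ comes from the periodic example. Treeability and measure treeability both pass down along Borel reductions. By Propositions 3.2 and 4.3, it therefore suffices to show that $E$ is Borel bireducible with the orbit relation of a free action.

For each component $K$ of each graph $\Sigma_n$, fix a base point. Let $H_K\le V$ consist of the labels of closed paths in $K$ at the base point. For $p\in K$, let $g_p\in V$ label a path in $K$ from the base point to $p$. Let $\Gamma$ be the countable group obtained from $V$ by adjoining, for each $K$, a letter $\tau_K$ commuting with $H_K$.

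Define a Borel cocycle $\kappa:F\times Y\to\Gamma$ on the free generators by
$$\kappa(a,y)=a,\qquad \kappa(t_n,y)=g_p\tau_Kg_p^{-1}\quad\text{where }p=z_n\in K.$$

**Claim.** *$\kappa(w,y)=1$ if and only if $wy=y$.*

*Proof.* If $(y,a)\in C_n$, then $g_{ap}^{-1}ag_p\in H_K$. Hence $\kappa(t_n,ay)\,a=a\,\kappa(t_n,y)$. So $\kappa(\cdot,y)$ kills the generators of the stabilizer $N_z$, and therefore all of $N_z$.

Conversely, suppose $\kappa(w,y)=1$. We induct on the number of letters $t_n^{\pm1}$ in $w$. If there are none, then $w=1$ because $V$ embeds in $\Gamma$.

Otherwise Britton's lemma gives
$$w=w_2\,t_n^{-\epsilon}v\,t_n^{\epsilon}\,w_1,\qquad v\in V,$$
where $p=(w_1z)_n$ and $vp$ lie in one component $K$ of $\Sigma_n$, and $g_{vp}^{-1}vg_p\in H_K$. Thus $v$ labels a path in $K$ starting at $p$. Applying $(*)$ along this path gives $wy=w_2vw_1y$.

Since $\kappa$ is trivial on stabilizers, $\kappa(w_2vw_1,y)=\kappa(w,y)=1$. By induction, $wy=w_2vw_1y=y$. ∎

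Put $\Lambda=\Gamma\times\bigoplus_{\mathbb N}\mathbb Z/2$. For $E$-related points $\omega=(x,y)$ and $\omega'=(x',wy)$, define
$$c(\omega',\omega)=\bigl(\kappa(w,y),\,x'-x\bigr).$$
By the claim, this is a well-defined Borel cocycle, and $c(\omega',\omega)=1$ only when $\omega'=\omega$.

On $(X\times Y)\times\Lambda$, identify $(\omega,\gamma)$ with $(\omega',c(\omega',\omega)\gamma)$ whenever $\omega\mathrel E\omega'$. Each class contains at most one point with any given second coordinate. An enumeration of $\Lambda$ therefore gives a Borel transversal, and the quotient is standard Borel.

The group $\Lambda$ acts freely on the quotient by $\delta[\omega,\gamma]=[\omega,\gamma\delta^{-1}]$. Two points $[\omega,\gamma]$ and $[\omega',\gamma']$ lie in the same orbit exactly when $\omega\mathrel E\omega'$. So this orbit relation is Borel bireducible with $E$. ∎

## 6. Proof of Theorem B

In this section $E$ comes from the Bernoulli example. It is measure treeable by Proposition 3.2. We show that a homomorphism to a free action must close up many squares that are not closed in $X\times Y$. The argument is in the spirit of Popa's spectral gap rigidity [P].

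### 6.1. A product model for the fibre

Let $\mathcal B_n$ be the $\sigma$-algebra on $Y$ generated by $z_0,\dots,z_{n-1}$ and $\lambda_0,\dots,\lambda_n$. These $\sigma$-algebras increase and together generate the Borel sets. The transformation $t_n$ fixes all these coordinates, so it fixes every $\mathcal B_n$-measurable function.

**Lemma 6.1.** *For each $n$ there are a probability-measure-preserving $V$-space $R$ and an almost everywhere defined, measure-preserving, $V$-equivariant map $\Psi:Z_n\times R\to Y$ with the following properties. The map $\Psi$ preserves the coordinate $z_n$, and it pulls back $\mathcal B_n$-measurable functions to functions on $R$.*

*Proof.* Let $R=\prod_{i\ne n}Z_i\times([0,1]^F)^{\mathbb N}$ with the product measure. Write $\eta_j\in[0,1]^F$ for the new coordinates, and let $(g\eta_j)(w)=\eta_j(wg)$.

Enumerate the left cosets of $V$ in $F$. Since $N_z^j\cap V=1$, a coset $D=wN_z^j$ meets each of them at most once. Let $\rho(D)$ be the point of $D$ in the first one it meets. Then $\rho(Dg)=\rho(D)g$ for $g\in V$.

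Define $\Psi$ by keeping $z$ and setting
$$\lambda_j(w)=\eta_j\bigl(\rho(wN_z^j)\bigr).$$
Distinct cosets receive independent uniform labels, so $\Psi$ is measure-preserving. Equivariance follows from $wN^j_{gz}=(wgN_z^j)g^{-1}$. The last assertion holds because $N_z^j$ depends only on $z_0,\dots,z_{j-1}$. ∎

### 6.2. A spectral estimate

**Lemma 6.2.** *Let $\Lambda$ be a countable group. Let $f,f':Y\times S\to\Lambda$ be $\mathcal B_n$-measurable in the first variable, and let $b:Y\to\Lambda$ be any Borel map. Put*
$$\Phi=\{(y,a):b(ay)f(y,a)=f'(y,a)b(y)\}.$$
*Then $|\Phi\cap C_n|-|\Phi\setminus C_n|\le\sqrt{2k-1}<12$.*

*Proof.* Pull everything back to $Z_n\times R$ using Lemma 6.1. For $a\in S$, define unitaries $A_a$ on $L^2(Z_n)$ and $B_a$ on $L^2(R\times\Lambda)$, with counting measure on $\Lambda$, by
$$(A_a\psi)(z_n)=z_n(1,a)\,\psi(az_n),$$
$$(B_a\psi)(r,\gamma)=\psi\bigl(ar,\ f'(r,a)\,\gamma\,f(r,a)^{-1}\bigr).$$
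Let $\xi\in L^2(Z_n\times R\times\Lambda)$ be the indicator function of the graph of $b$. It is a unit vector, and
$$\sum_{a\in S}\langle(A_a\otimes B_a)\xi,\xi\rangle=|\Phi\cap C_n|-|\Phi\setminus C_n|.$$

The functions $\chi_P=\prod_{e\in P}z_n(e)$, for finite $P\subseteq V\times S$, form an orthonormal basis of $L^2(Z_n)$. View $(h,a)$ as the edge from $h$ to $ah$ in the Cayley tree of $V$. Let $[1,g]$ be the set of edges of the geodesic from $1$ to $g$, and let $Pg=\{(hg,a):(h,a)\in P\}$. Then
$$P\cdot g=Pg\mathbin\triangle[1,g]$$
defines a right action of $V$ on finite sets of edges, and $A_a\chi_P=\chi_{P\cdot a}$.

This action is free. If $P\cdot g=P$, then every power of $g$ has length at most twice the cardinality of $P$, so $g=1$. Hence the pairs $\{P,P\cdot a\}$ form a $2k$-regular forest.

Orient each tree of this forest towards an end. Each vertex then has one parent and $q=2k-1$ children. Write $\xi=\sum_P\chi_P\otimes\xi_P$. For a parent $P$ and a child $P'$,
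$$\|\xi_P\|\,\|\xi_{P'}\|\le\tfrac12\bigl(q^{-1/2}\|\xi_P\|^2+q^{1/2}\|\xi_{P'}\|^2\bigr).$$
Summing over the edges of the forest gives Kesten's bound:
$$\sum_a\bigl|\langle(A_a\otimes B_a)\xi,\xi\rangle\bigr|\le\sum_{P,a}\|\xi_P\|\,\|\xi_{P\cdot a}\|\le\sqrt q\sum_P\|\xi_P\|^2=\sqrt q.\qquad∎$$

### 6.3. The squares that are not closed

**Lemma 6.3.** *Fix $n$ and put $t=t_n$. The multigraph on $Y$ with an edge from $tay$ to $aty$ for each $(y,a)\notin C_n$ is a forest.*

*Proof.* Put $d_a=ata^{-1}t^{-1}$. Each edge has the form $y'\to d_ay'$, where $y'$ lies over a point $z'\in Z$ and $e_a=(a^{-1}z',a)\notin C_n$. The elements $d_a$ act trivially on $Z$, so $z'$ is constant along paths.

A cycle would give a nonempty reduced word in the symbols $d_a^{\pm1}$ that fixes a point over $z'$ and involves only letters $a$ with $e_a\notin C_n$. Write this word out in $S^{\pm1}$ and $t^{\pm1}$.

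Every letter $a^{\pm1}$ crosses $e_a$. Whenever two successive letters from $S^{\pm1}$ are mutually inverse, exactly one letter $t^{\pm1}$ separates them. Since $t\notin\Theta_{e_a}$, this contradicts Lemma 2.1. ∎

### 6.4. The contradiction

Suppose $h$ is a countable-to-one Borel homomorphism from $E$ to the orbit relation of a free Borel action of a countable group $\Lambda$. Define $\alpha_x:Y\times S\to\Lambda$ by
$$h(x,ay)=\alpha_x(y,a)\,h(x,y).$$

Choose increasing countable algebras $\mathcal A_n$ generating $\mathcal B_n$. Let $m(x)$ be the least $n$ for which some finite-valued $\mathcal A_n$-measurable $f:Y\times S\to\Lambda$ satisfies $|\{\alpha_x\ne f\}|<1$. Such an $n$ exists because $\bigcup_n\mathcal A_n$ is dense in the measure algebra. There are only countably many candidates $f$, so $m$ is Borel.

Take $n,x,x'$ from Lemma 4.1. Let $f$ and $f'$ be the corresponding $\mathcal B_n$-measurable approximations to $\alpha_x$ and $\alpha_{x'}$. Put $t=t_n$, and define $b:Y\to\Lambda$ by
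$$h(x',ty)=b(y)\,h(x,y).$$
Let $\Phi$ be as in Lemma 6.2.

Call $(y,a)$ *regular* if $\alpha_x(y,a)=f(y,a)$ and $\alpha_{x'}(ty,a)=f'(ty,a)$. The irregular edges have total size less than $2$. Since $f'(ty,a)=f'(y,a)$, every regular edge satisfies
$$h(x',tay)=b(ay)f(y,a)\,h(x,y),\qquad h(x',aty)=f'(y,a)b(y)\,h(x,y).$$
By freeness, a regular edge lies in $\Phi$ if and only if
$$h(x',tay)=h(x',aty).\tag{$**$}$$

By $(*)$, all regular edges of $C_n$ lie in $\Phi$. So $|\Phi\cap C_n|>30$, and Lemma 6.2 gives $|\Phi\setminus C_n|>18$. The set $C$ of regular edges in $\Phi\setminus C_n$ therefore has size greater than $16$.

Join $tay$ to $aty$ for each $(y,a)\in C$. By Lemma 6.3 this gives a forest. By $(**)$, the countable-to-one Borel map $h(x',\cdot)$ is constant on its components. Lemma 4.2 gives $|C|\le1$, a contradiction.

A Borel reduction between CBERs is countable-to-one, so $E$ is not essentially free. ∎

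## 7. Proof of Theorem C

We use the following result.

**Theorem (Steifer [S]).** *Let $f:2^{\mathbb N}\to2^{\mathbb N}$ be a countable-to-one Borel map such that $x\equiv_Ty$ implies $f(x)\equiv_Tf(y)$. Then for every $b$ there is an $x$ with $b\le_Tf(x)$.*

The deduction follows the way Thomas [T2] used Martin's conjecture to show that universality is lost on a conull set.

Realize the universal CBER $E_\infty$ as the shift relation of $\mathbb F_2$ on $2^{\mathbb F_2}$. Identify this space computably with $2^{\mathbb N}$, so that $E_\infty\subseteq{\equiv_T}$.

Let $M\subseteq2^{\mathbb N}$ be the Borel set of codes for probability measures on $2^{\mathbb N}$. A code $p$ for $\mu_p$ lists rational approximations, to each prescribed accuracy, of the measures of all cylinders. Put
$$D_p=\{x:p'\not\le_Tx\},$$
where $p'$ is the Turing jump of $p$. This is an $E_\infty$-invariant Borel set.

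The set $D_p$ is $\mu_p$-conull, by Sacks's majority vote argument. Otherwise a single Turing functional computes $p'$ on a set of relative measure greater than $3/4$ in some cylinder. Then $p$ computes each bit of $p'$ by searching for a subset of that cylinder of relative measure greater than $1/2$ on which the functional returns one answer. This is impossible.

On $\{(p,x):p\in M,\ x\in D_p\}$ define the CBER
$$(p,x)\mathrel U(q,y)\iff p=q\text{ and }x\mathrel{E_\infty}y.$$

*$U$ is measure universal.* Given a CBER and a measure $\mu$ on its domain, take a Borel reduction $f$ to $E_\infty$ and a code $p$ for $f_*\mu$. Then $x\mapsto(p,f(x))$ is a reduction to $U$ on the conull set $f^{-1}(D_p)$.

*$U$ is not universal.* Suppose $(g_0,g_1)$ is a Borel reduction of $\equiv_T$ to $U$. The map $g_0$ is constant on Turing degrees. Martin's cone theorem says that a Borel set of degrees contains a cone or is disjoint from one. Applied to each bit, it shows that $g_0$ has a constant value $p$ on the cone above some $b$.

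Then $x\mapsto g_1(b\oplus x)$ is countable-to-one, preserves Turing equivalence, and has range in $D_p$. This contradicts Steifer's theorem. ∎

## 8. A limit of the method

Our lower bounds are insensitive to sets that are null in comeager many fibres. No argument with this feature can show that a measure hyperfinite relation is not hyperfinite. The proof below is modelled on that of generic hyperfiniteness.

**Proposition 8.1.** *Let $E$ be a CBER on $\Omega$ that is hyperfinite almost everywhere for every measure. Let $(\mu_x)_{x\in P}$ be a Borel family of probability measures on $\Omega$, indexed by a Polish space $P$. Then $E$ is hyperfinite on an invariant Borel set that is $\mu_x$-conull for comeager many $x$.*

*Proof.* Let a countable group $G$ generate $E$. By averaging translates, we may assume that each $\mu_x$ is quasi-invariant. Fix a countable algebra $\mathcal A$ generating the Borel sets of $\Omega$.

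Suppose we are given a finite Borel subrelation $R\subseteq E$, an element $g\in G$, a number $\varepsilon>0$, and a nonempty open set $O\subseteq P$. For a Borel set $A$, consider the locally finite graph consisting of $R$ and the edges $\{\omega,g\omega\}$ with $\omega\in A$. Let $R_A\supseteq R$ be the finite relation obtained by merging each finite component of this graph into one class.

Fix $x$. Take an increasing sequence of finite relations exhausting $E$ almost everywhere for $\mu_x$. Merge the $R$-classes that lie in a common class of a late term of this sequence. This yields a set $A^*$ with $\mu_x(A^*)>1-\varepsilon$ whose graph has only finite components.

Approximate $A^*$ by members of $\mathcal A$ with summable errors. By quasi-invariance and Borel–Cantelli, almost every component is eventually reproduced exactly. So some $A\in\mathcal A$ satisfies
$$\mu_x\{\omega:\omega\mathrel{R_A}g\omega\}>1-\varepsilon.$$
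Since $\mathcal A$ is countable, a single $A$ works for nonmeager many $x\in O$.

Apply this step recursively to all triples $(g,\varepsilon,O)$ with $\varepsilon$ rational and $O$ basic open. We obtain an increasing sequence of finite Borel relations, with union $R_\infty$. For each $g$ and $\varepsilon$, the Borel set of $x$ with
$$\mu_x\{\omega:\omega\mathrel{R_\infty}g\omega\}>1-\varepsilon$$
is nonmeager in every nonempty open set, so it is comeager. Hence $\{\omega:[\omega]_{R_\infty}=[\omega]_E\}$ is the required set. ∎
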